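# The Reeder–Yu conductor formula and the rigidity of Kloosterman sheaves in every characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** To a stable vector in a dual Vinberg representation of order $m$, Yun attached a $\hat G$-local system on $\mathbb G_m$. For split $G$ we prove that its local monodromy at $\infty$ has no invariants in $\hat{\mathfrak g}$ and has adjoint Swan conductor $|\Phi|/m$, as Reeder and Yu predicted. We also prove that it is cohomologically rigid, as Yun conjectured. There is no restriction on the characteristic, the grading or the stable vector.

## 1. Introduction

Let $G$ be a split, simply connected, almost simple group, with maximal torus $T$, roots $\Phi$, rank $r$ and Weyl group $W$. Let $\hat G$ be its dual group over $\bar{\mathbb Q}_\ell$. Let $k=\mathbb F_q$ have characteristic $p\ne\ell$, fix a nontrivial character $\psi$ of $k$, and put $K=k((1/t))$.

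Let $\mathbf P\supset\mathbf P^+\supset\mathbf P^{++}$ be the first steps of the Moy–Prasad filtration of $G(K)$ at the barycentre $\xi$ of a facet, and let $m$ be the order of $\xi$. The reductive group $L=\mathbf P/\mathbf P^+$ acts on $V=\mathbf P^+/\mathbf P^{++}$. A functional $\lambda\in V^*$ is *stable* if, over $\bar k$, its orbit is closed and its stabilizer is finite.

For stable $\lambda$, Reeder and Yu showed that the compact induction of $\psi\lambda$ from $\mathbf P^+$ is a finite sum of supercuspidal representations, called epipelagic. Guided by the formal degree conjecture, they predicted [RY, §7.1] that the corresponding Langlands parameters satisfy

$$\hat{\mathfrak g}^{I}=0,\qquad \operatorname{Sw}(\hat{\mathfrak g})=|\Phi|/m, \tag{RY}$$

where $I$ is the inertia group of $K$.

Generalizing [HNY], Yun [Y] constructed a $\hat G$-local system $\mathrm{Kl}_\lambda=\mathrm{Kl}_{\hat G,\mathbf P}(1,\lambda)$ on $\mathbb G_m$ whose monodromy at $\infty$ is such a parameter. He posed the computation of its Swan conductors as an open problem. He also conjectured that it is rigid, and showed that cohomological rigidity would follow from (RY).

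**Theorem A.** *For every $p$, every $\mathbf P$ and every stable $\lambda\in V^*(k)$, the local monodromy of $\mathrm{Kl}_\lambda$ at $\infty$ satisfies (RY). Moreover $H^*(\mathbb P^1_{\bar k},j_*\operatorname{Ad}\mathrm{Kl}_\lambda)=0$, where $j_*$ is the underived direct image from $\mathbb G_m$.*

View $L$ as the Levi subgroup of $\mathbf P$ containing $T$, and let $A$ be the stabilizer of $\lambda$ in $L(k)$. Extend $\psi\lambda$ to $A\mathbf P^+$, trivially on $A$. Its compact induction $\pi_\lambda$ is irreducible and supercuspidal [RY, Prop. 2.4].

**Theorem B.** *For every $p$ and every stable $\lambda$, the Genestier–Lafforgue parameter of $\pi_\lambda$ satisfies (RY). In particular, it lies in no proper parabolic subgroup of $\hat G$.*

### Previous results

- When $m$ is the Coxeter number $h$, Theorem A is due to Heinloth–Ngô–Yun [HNY] and, for all $p$, Xu–Zhu [XZ].
- Xu–Yi [XY] proved Theorem A assuming that $p\nmid m$ and that the order $m$ gradings of both $\mathfrak g$ and $\hat{\mathfrak g}$ have Kac coordinate $s_0=1$.
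- For $p\nmid|W|$, Cotner–Feng [CF] identified the Fargues–Scholze parameters of supercuspidal representations with Kaletha's explicit parameters on inertia.
- For classical groups and odd $p$, Tam [T] proved the conductor formula for the parameters defined by endoscopic lifting. Fu–Gu [FG] computed Euler characteristics of Yun's sheaves in the standard representations of symplectic and orthogonal groups.

Theorem A removes both hypotheses of [XY]. The main new case is $p\mid m$ with $m<h$, for example $E_8$ with $p=m\in\{2,3,5\}$, or the classical groups with $p=2$. When $p\mid m$, stable vectors need not be regular semisimple, and wild inertia need not map into a torus.

Our results concern split groups in equal characteristic. Theorem B treats the constituent $\pi_\lambda$ for each $\lambda$. We make no claim about the constituents indexed by nontrivial representations of $A$.

### Method

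We start from the idea of Romano's paper [R] on $F_4$. She treats $V^*$ as a representation over $\mathbb Z$ and tests stability on the Hilbert–Mumford subspaces, which do not depend on the field. She finds that stability is the nonvanishing of an integral discriminant, even at primes where regular semisimplicity fails.

We use a geometric form of this idea. The Hilbert–Mumford criterion forces a certain hypersurface, defined over $\mathbb Z$, to be nonsingular along each Schubert stratum (§3). The inertia invariants are computed by counting points on this hypersurface (§4). They can therefore be transported from large primes (§5) to all primes (§6). The group $G_2$ with $p\mid m$ needs a short separate argument (§7).

The Higgs field of §3 comes from the Hitchin-system view of Kloosterman sheaves in [Z]. The squeeze on the conductor in §7 is an $\ell$-adic counterpart of the comparison with characteristic zero in [XZ].

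## 2. Set-up and quoted results

Sheaf operations are derived, except for $j_*$ in Theorem A and §7. "ULA" means universally locally acyclic.

### 2.1. Stability over $\mathbb Z$

Put $\eta=m\xi$. Grade $\mathfrak g[t^{\pm1}]$ by

$$\deg(t^{-n}e_\alpha)=\langle\alpha,\eta\rangle+mn,\qquad \deg(t^{-n}\mathfrak t)=mn.$$

The Lie algebras of $\mathbf P,\mathbf P^+,\mathbf P^{++}$ are the completed spans of the degrees $\ge0,\ \ge1,\ \ge2$. The degrees $\le0$ define a parahoric $\mathbf Q\subset G(k((t)))$. The pair $(L,V)$ is defined over $\mathbb Z$.

If a stable vector exists in any characteristic, then $m$ is the order of a regular elliptic element of $W$, and $\xi$ is conjugate to $\check\rho/m$ [FR]. In particular $m\ge2$, and by [RLYG]

$$d:=\dim L=|\Phi|/m .$$

For a cocharacter $\beta$ of $T$, let $V_{\beta<0}$ be the sum of the negative weight spaces. The Hilbert–Mumford criterion reads:

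**(HM)** $\lambda$ is stable if and only if no $L(\bar k)$-conjugate of $\lambda$ vanishes on $V_{\beta<0}$ for any $\beta\ne0$.

There are finitely many subspaces $V_{\beta<0}$. Each is defined over $\mathbb Z$ and preserved by a parabolic subgroup of $L$. Hence the non-stable locus is closed over $\mathbb Z$. Put $R=\mathbb Z[\zeta_m,1/\ell]$ and let $B\subset V^*_R$ be the stable locus. It is regular and irreducible.

Theorem A is insensitive to enlarging $k$. So we regard $\lambda$ as a $k$-point of $B$.

### 2.2. The Kloosterman sheaf

Let $\mathrm{Bun}$ classify $G$-bundles on $\mathbb P^1$ with level $\mathbf Q$ at $0$ and level $\mathbf P^+$ at $\infty$. The trivial bundle $*$ is an open point with no automorphisms.

Let $\mathrm{Gr}=G((z))/G[[z]]$. With $z=t-x$, a point $(g,x)\in \mathrm{Gr}\times\mathbb G_m$ defines a modification $\mathcal E_{g,x}$ of $*$ at $x$. Let $\mathcal Y$ be the open locus where $\mathcal E_{g,x}\cong *$. It is the ind-affine ind-scheme of pairs $(\gamma,x)$, where $\gamma:\mathbb P^1\setminus\{0,x,\infty\}\to G$ lies in $\mathbf Q$ at $0$ and in $\mathbf P^+$ at $\infty$. Put

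$$a(\gamma,x)=\lambda(\gamma \bmod \mathbf P^{++}).$$

The function $a$ has weight one for the $\mathbb G_m$-action

$$s\cdot(\gamma,x)=\big(\eta(s)\gamma(s^{-m}t)\eta(s)^{-1},\ s^mx\big). \tag{1}$$

Let $F$ be the Satake sheaf of the representation $\hat{\mathfrak g}$. Its support $\overline{\mathrm{Gr}}$ consists of the base point $1$ and the orbits $\mathrm{Gr}_\nu$ with $\nu$ a coroot. The stalk $F_1$ lies in even degrees and has total dimension $r$. Its Frobenius trace is a Laurent polynomial in $q$ independent of $p$ [Lu]. Put $Y=\mathcal Y\cap(\overline{\mathrm{Gr}}\times\mathbb G_m)$, an affine scheme.

We use three results of Yun, which hold in every characteristic.

**(Y1)** [Y, §3] The local system $E=\operatorname{Ad}\mathrm{Kl}_\lambda$ is pure and equals $\mathrm{pr}_!(F\otimes a^*\mathcal L_\psi)$, where $\mathrm{pr}:Y\to\mathbb G_m$.

**(Y2)** [Y, §§4–5] $\mathrm{Kl}_\lambda$ is tame at $0$. Its monodromy $u$ lies in the unipotent class attached to the two-sided cell of the longest element of the Weyl group of $L$. In particular $\dim\hat{\mathfrak g}^u=\dim L=d$.

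**(Y3)** [Y, §§2–3] $\mathrm{Kl}_\lambda$ gives the Satake parameters of a cuspidal automorphic representation. It is generated by the function on $\Gamma_0\backslash G(K)$ that is supported on $\Gamma_0\mathbf P^+$ and equals $\psi\lambda$ on $\mathbf P^+$. Here $\Gamma_0=G(k[t^{\pm1}])\cap\mathbf Q$.

The affine scheme $Y$, the action (1) and the function $a$ on $Y\times V^*$ are defined over $\mathbb Z$. We also use the standard fact that $F$ is the fibre of an equivariant, relatively perverse, ULA complex over $\mathbb Z[1/\ell]$. This follows from the Demazure resolutions over $\mathbb Z$; see [HS] for the formalism.

### 2.3. Transversality

Let a smooth group $J$ act on $Z$, and let $\mathcal G$ be an equivariant complex. Call a tuple of functions $\varphi=(\varphi_1,\dots,\varphi_n)$ *transversal* at $y\in Z$ if $g\mapsto\varphi(gy)$ is submersive at $g=1$.

In that case the maps $(g,y')\mapsto gy'$ and $(g,y')\mapsto(\varphi(gy'),y')$ are both smooth at $(1,y)$. So $(Z,\mathcal G,\varphi)$ is smooth-locally isomorphic to $(\mathbb A^n\times Z,\ \bar{\mathbb Q}_\ell\boxtimes\mathcal G,\ \mathrm{pr}_1)$. If $\varphi(y)=0$, this has the following consequences near $y$.

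- **(T1)** For $n=1$, the vanishing cycles are zero, and $i^!\mathcal G\cong i^*\mathcal G(-1)[-2]$ for $i:\{\varphi=0\}\to Z$.
- **(T2)** If $\mathcal G$ is ULA over a base, then so is its restriction to $\{\varphi=0\}$.
- **(T3)** For $j:\{\varphi_1\cdots\varphi_n\neq0\}\to Z$, the Frobenius trace of $j_*j^*\mathcal G$ at $y$ is $(1-q)^n$ times that of $\mathcal G$. For $n=2$, the nearby cycles of $\varphi_1\varphi_2$ at $y$ have Euler characteristic $0$.

On $\overline{\mathrm{Gr}}\times\mathbb A^1$ we take $J$ to be a finite-dimensional quotient of $G[[z]]$ times the translations in $x$. A function is then transversal exactly where its restriction to the stratum is non-critical.

## 3. Stability implies transversality

In this section we work over $\bar k$. Define a $\mathfrak g^*$-valued form on $\mathbb G_m$ by

$$X=\sum_{\deg(t^{-n}e_\alpha)=1}\lambda(t^{-n}e_\alpha)\,t^ne_\alpha^*\,\frac{dt}{t}.$$

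Then $\operatorname{Res}_0\langle X,y\rangle=0$ for $y\in\operatorname{Lie}\mathbf Q$, and $\operatorname{Res}_\infty\langle X,y\rangle=-\lambda(y)$ for $y\in\operatorname{Lie}\mathbf P^+$.

At a point $x$, expand $X=(X_0+X_1z+\cdots)dz$. As functions of $x$, the coefficients satisfy

$$X_1=\partial_xX_0,\qquad X_0(s^mx)=s^{1-m}\operatorname{Ad}(\eta(s))X_0(x). \tag{2}$$

For any $\omega\in\mathfrak g^*[[z]]dz$, define the closed set

$$\operatorname{Sp}(\omega)=\{g\in\mathrm{Gr}:\operatorname{Ad}(g^{-1})\omega\text{ has no pole}\}.$$

Call $\omega$ *discrete* if $\operatorname{Sp}(\omega)$ meets every Schubert variety in a finite set.

**Lemma 1.** *At every $x\in\bar k^\times$ we have $\operatorname{Sp}(X)\subset\mathcal Y_x$, and $X$ is discrete. If $p\nmid m$, then $X_0\,dz$ is also discrete.*

*Proof.* Let $g\in\operatorname{Sp}(X)$, and let $y$ be an infinitesimal automorphism of $\mathcal E_{g,x}$. The form $\langle X,y\rangle$ is regular on $\mathbb G_m$ and has no residue at $0$. By the residue theorem, $\lambda$ kills the image of $y$ in $V$.

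Suppose $\mathcal E_{g,x}\not\cong *$. By the Birkhoff decomposition it is represented in $\Gamma_0\backslash G(K)/\mathbf P^+$ by $\tilde wl$. Here $l\in L$, and $\tilde w$ is an affine Weyl group element with $\beta=m(\tilde w^{-1}\xi-\xi)\neq0$.

If $e$ is a root vector of degree $1$ with root $\alpha$, then $\tilde we$ has degree $1+\langle\alpha,\beta\rangle$. When $\langle\alpha,\beta\rangle<0$, it lies in $\operatorname{Lie}\Gamma_0$. It is then an infinitesimal automorphism with image $l^{-1}e$ in $V$. Hence $l\lambda$ kills $V_{\beta<0}$, contradicting (HM).

Thus $\operatorname{Sp}(X)\subset\mathcal Y_x$. Its intersection with a Schubert variety is both projective and affine, hence finite.

If $p\nmid m$, put $s=(1+z/x)^{1/m}$ in (2). This shows that $X$ is a unit times a $T_{\rm ad}[[z]]$-conjugate of $X_0\,dz$. ∎

Let $C\subset\overline{\mathrm{Gr}}$ be the intersection with the big cell. Its points are loops $w=1+w_1z^{-1}+\cdots\in G[z^{-1}]$, with $w_1\in\mathfrak g$. The rotation $(\rho\cdot w)(z)=w(z/\rho)$ contracts $C$ to $1$.

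**Lemma 2.** *Let $\omega=(\omega_0+\omega_1z+\cdots)dz$ be discrete. If $G=G_2$, assume that $\omega_0\,dz$ is also discrete.*

*(a) If $\nu$ is a coroot and $z^{-\nu}\in\operatorname{Sp}(\omega)$, then $\omega_0(H_\nu)\ne0$, where $H_\nu=d\nu(1)$.*

*(b) If $w\in C\setminus1$ lies in $\operatorname{Sp}(\omega_0\,dz)$, then $\omega_1(w_1)\ne0$.*

*Proof.* Given a coroot $\nu$, let $\mathfrak g=\bigoplus\mathfrak g_i$ be the grading it defines. Assume first that $G\neq G_2$, so that $|i|\le2$.

*The pieces of degree $\pm2$.* There is a homomorphism $\mathrm{Spin}_{2n+1}\to G$ that is an isomorphism on root groups and carries the coroot $2\varepsilon_1$ to $\nu$. Its roots $\varepsilon_1$ and $\varepsilon_1\pm\varepsilon_j$ are exactly the roots of $G$ of degree $2$. For the coroot of a long root, $n=1$. For that of a short root, one takes the subsystem $B_n$, $B_2$, $B_4$ in type $B_n$, $C$, $F_4$ respectively.

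Thus $\mathfrak g_2$ and $\mathfrak g_{-2}$ are two copies of a split quadratic space of odd dimension $2n-1$, with form $\kappa$. The two copies $v_\pm$ of a vector $v$ satisfy $[v_+,v_-]=\pm\kappa(v)H_\nu$. This identity holds over $\mathbb Z$. Nonzero isotropic vectors are $\mathrm{Spin}_{2n-1}$-conjugate to long root vectors.

Let $u_\pm:\mathfrak g_{\pm2}\to G$ be the corresponding vector subgroups, and put

$$b(e,v)=\omega_0([e,v]),\qquad N=\{e\in\mathfrak g_2: b(e,\mathfrak g_{-2})=0\}.$$

If $\omega_0(H_\nu)=0$, then $b$ is alternating, so $\dim N$ is odd.

*An excluded configuration.* For discrete $\omega$, the following cannot hold together:

$$\omega_0(\mathfrak g_1+\mathfrak g_2)=0,\qquad\omega_1(\mathfrak g_2)=0,\qquad N\ne0. \tag{3}$$

Indeed, take $0\neq e\in N$. For $y\in\mathfrak g$ and $c\in\bar k$,

$$\operatorname{Ad}(u_+(ce/z))y=y+cz^{-1}[e,y]+c^2z^{-2}y',\qquad y'\in\mathfrak g_2 .$$

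Under (3), the pairing of this with $\omega$ has no pole. So the whole curve $c\mapsto u_+(ce/z)$ lies in $\operatorname{Sp}(\omega)$, which is impossible.

*Proof of (a).* The condition $z^{-\nu}\in\operatorname{Sp}(\omega)$ gives the first two conditions in (3). If $\omega_0(H_\nu)=0$, then $\dim N$ is odd, which gives the third.

*Proof of (b).* Let $w\in\mathrm{Gr}_\nu$. After conjugating by $G(\bar k)$, we have $w=u_-(zv)z^{-\nu}$ in $\mathrm{Gr}$ for some $v\in\mathfrak g_{-2}$.

If $v=0$, this point is not in the big cell. If $v\neq0$ is isotropic, we may take it to be a root vector for a long root $-\alpha$. The Bruhat decomposition in $\mathrm{SL}_2$ then gives $w=u_\alpha(c/z)z^{\alpha^\vee-\nu}$ in $\mathrm{Gr}$, which is again outside the big cell.

So $\kappa(v)\ne0$. The Bruhat decomposition in $\mathrm{Spin}_{2n+1}$ gives $u_-(v)=u_+(e)\,\dot s\,u_+(e')$, with $\dot s$ inverting $\nu$. Conjugating by $z^{-\nu/2}$ gives

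$$u_-(zv)z^{-\nu}=u_+(e/z)\,\dot s\,u_+(ze').$$

Hence $w=u_+(e/z)$ and $w_1=e\neq0$.

The set $\operatorname{Sp}(\omega_0\,dz)$ is closed and stable under rotation, so it contains $z^{-\nu}$. Therefore $\omega_0(\mathfrak g_1+\mathfrak g_2)=0$. It follows that, for $e''\in\mathfrak g_2$, the point $u_+(e''/z)$ lies in $\operatorname{Sp}(\omega_0\,dz)$ if and only if $e''\in N$. In particular $e\in N$.

Suppose $\omega_1(e)=0$. We claim that $N=\bar ke$. This is clear for $n=1$, and we treat that case first.

For $n>1$, the case $n=1$ of (b) shows that $N\cap\ker\omega_1$ contains no nonzero isotropic vector. Hence it is the line $\bar ke$, with $\kappa(e)\neq0$, and $\dim N\le2$. Now $0=b(e_+,e_-)=\pm\kappa(e)\omega_0(H_\nu)$, so $\dim N$ is odd. This proves the claim.

Thus $\omega_1|_{\mathfrak g_2}$ vanishes on $N$, so it equals $b(\cdot,v')$ for some $v'\in\mathfrak g_{-2}$. Conjugating $\omega$ by $u_-(\pm zv')$ preserves $\omega_0$ and discreteness, and makes $\omega_1(\mathfrak g_2)=0$. Then (3) holds, a contradiction.

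*The case $G=G_2$.* The finite, rotation-stable set $\operatorname{Sp}(\omega_0\,dz)\cap C$ is $\{1\}$, so (b) is vacuous. Also, the stabilizer of $\omega_0$ contains no subgroup $\phi:\mathbb G_a\hookrightarrow G$, since the points $\phi(c/z)$ would lie in $\operatorname{Sp}(\omega_0\,dz)$.

In (a), $\omega_0$ kills $\mathfrak g_{>0}$. The unipotent group with Lie algebra $\mathfrak g_{>0}$ acts on the affine space $\omega_0+(\mathfrak g_{\ge0})^\perp$, which has the same dimension as the group. The orbit of $\omega_0$ is closed and has finite stabilizer, so it is the whole space. We may therefore conjugate $\omega_0$ so that it kills every $\mathfrak g_i$ with $i\ne0$, without changing $\omega_0(H_\nu)$.

Here $\mathfrak g_{\pm2}$ are the root lines belonging to $\pm\nu$, and $\mathfrak g_{-4}=0$. So if $\omega_0(H_\nu)=0$, the root group with Lie algebra $\mathfrak g_2$ fixes $\omega_0$. This is a contradiction. ∎

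Define $a_1(w,x)=X_0(x)(w_1)$ on $C\times\mathbb G_m$. Consider the hypothesis

**(H)** $G\ne G_2$, or $p\nmid m$.

**Proposition 3.** *Assume (H).*

*(i) The function $a$ is transversal on $Y$ away from the unit section $\{1\}\times\mathbb G_m$.*

*(ii) The function $a_1$ is transversal on $(C\setminus1)\times\mathbb G_m$.*

*(iii) Near $\rho=0$ we have $a(\rho\cdot w,x)=\rho\,\tilde a(w,\rho,x)$, with $\tilde a$ regular and $\tilde a|_{\rho=0}=a_1$.*

*Proof.* Deform the image in $\mathrm{Gr}$ of $\gamma\in\mathcal Y_x$ to $(1+\epsilon y)\gamma$, where $y\in\mathfrak g((z))$. The new global representative is $\gamma(1+\epsilon y')$. Here $y'$ satisfies the level conditions at $0$ and $\infty$, and has the same polar part at $x$ as $\operatorname{Ad}(\gamma^{-1})y$. The residue theorem gives

$$da(y)=\lambda(y')=\operatorname{Res}_x\langle \operatorname{Ad}(\gamma)X,\,y\rangle. \tag{4}$$

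Taking $\gamma=1$ and $y=w_1/z$ proves (iii).

(i) Suppose $a$ is not transversal at $(\gamma,x)$, with $\gamma\ne1$. Taking $y\in\mathfrak g[[z]]$ in (4) shows that $\operatorname{Ad}(\gamma)X$ is regular at $x$, hence on all of $\mathbb G_m$.

Use residues to view $\operatorname{Ad}(\gamma)X$ and $X$ as functionals on $\mathfrak g[t^{\pm1}]$. They agree in degrees $\ge1$ because $\gamma\in\mathbf P^+$. Both vanish in degrees $\le0$ because $\gamma\in\mathbf Q$. So $\operatorname{Ad}(\gamma)X=X$, and $\gamma\in\operatorname{Sp}(X)$.

Represent $\gamma$ in $\mathrm{Gr}$ by $g=g_0z^{-\nu}$, with $g_0\in G[[z]]$ and $\nu$ a coroot. Translation in $x$ is the deformation

$$y=-g'g^{-1}=-g_0'g_0^{-1}+z^{-1}\operatorname{Ad}(g_0)H_\nu .$$

By (4), $\partial_xa=\omega_0(H_\nu)$, where $\omega=\operatorname{Ad}(g_0^{-1})X$. This is nonzero by Lemmas 1 and 2(a), a contradiction.

(ii) Repeat the computation (4) with the constant form $X_0\,dz$. It shows that $a_1$ is critical along the $G[[z]]$-orbit of $w$ only if $\operatorname{Ad}(w)X_0$ has no pole at $z=0$. In that case $\operatorname{Ad}(w)X_0$ is constant and equals $X_0$, so $w\in\operatorname{Sp}(X_0\,dz)$. Then $\partial_xa_1=X_1(w_1)\neq0$ by Lemma 2(b). ∎

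## 4. A formula for the inertia invariants

Let $\mathcal H=\mathbb A^1\times\overline{\mathrm{Gr}}\times\mathbb G_m$, with first coordinate $c$. Let $\mathcal K$ be the extension by zero of $F$ from the graph $\{c=a\}\cong Y$. Its proper pushforward to $\mathbb A^1\times\mathbb G_m$ is $M=(a,x)_!F$. Put $M_1=M|_{x=1}$.

**Lemma 4.** *Assume (H). The conclusions of (T1) hold for $(\mathcal K,c)$ at every point of $\{c=0\}$ outside the unit section. If $p\nmid m$, the same is true on the slice $x=1$.*

*Proof.* Over $Y$ this is Proposition 3(i). For the slice, note that where $a=0$ the tangent vector to the action (1) is killed by $da$. Its $x$-component $mx$ is nonzero if $p\nmid m$.

Now consider a point with $(g,x)\notin Y$. Let $\mathrm{Bun}'\to\mathrm{Bun}$ be the $\mathbb G_a$-torsor obtained by pushing out, along $\lambda$, the $V$-torsor of $\mathbf P^{++}$-level structures. The preimage of $*$ is an open $\mathbb A^1\subset\mathrm{Bun}'$.

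The space $\mathcal H$ is the open part of the bounded Hecke stack $\{(\mathcal E_1\dashrightarrow\mathcal E_2,x)\}$ of $\mathrm{Bun}'$ where $\mathcal E_1\in\mathbb A^1$. Up to sign, $c$ is the coordinate of $\mathcal E_1$. The complex $\mathcal K$ is the Satake sheaf tensored with the pullback, through $\mathcal E_2$, of a sheaf $\Delta$ on $\mathrm{Bun}'$. Here $\Delta$ is the skyscraper at $0\in\mathbb A^1$, extended by zero.

Choose a smooth chart $U$ for $(\mathcal E_2,x)$ on which $\mathcal E_2$ is trivialized to high order at $x$. Over $U$, the Hecke stack is $U\times\overline{\mathrm{Gr}}$ and the complex is $\Delta_U\boxtimes F$. This complex is equivariant for the automorphisms of $\mathcal E_2$ on the formal disc at $x$.

The Lie algebra of that group is $\operatorname{Ad}(g)\mathfrak g[[z]]$. By (4) with $\gamma=1$, an element $y$ of it changes $c$ by $\pm\operatorname{Res}_x\langle X,y\rangle$. By Lemma 1, $g\notin\operatorname{Sp}(X)$, so this is nonzero for some $y$. Hence $c$ is transversal, even with $x$ fixed. ∎

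Rotation acts freely on $C\setminus1$, in the scheme-theoretic sense. Indeed, a loop fixed by $\mu_n$ lies in $G[z^{-n}]$, so its Cartan type is divisible by $n$, whereas coroots are primitive in the coroot lattice.

So $C\setminus1$ is a $\mathbb G_m$-torsor over a projective scheme $S$, and $F$ descends to $S$. Let $D\subset S\times\mathbb G_m$ be the hypersurface $a_1=0$. Write $f$ for the Frobenius trace function of $F$, and put

$$\tau(\lambda)=\sum_{x\in k^\times}\Big(f(1)-\sum_{S(k)}f+q\sum_{D_x(k)}f\Big).$$

**Proposition 5.** *Assume (H). Then $\operatorname{tr}(\mathrm{Frob},R\Gamma(I,E))=-\tau(\lambda)$. Consequently $E^I=0$ if and only if $\tau(\lambda)=0$ over every finite extension of $k$.*

*Proof.* Let $i$ denote the inclusion of $\{c=0\}$. For a complex $\mathcal G$, define the function $\delta\mathcal G=\operatorname{tr}(i^!\mathcal G)-q\operatorname{tr}(i^*\mathcal G)$. The operation $\delta$ commutes with proper pushforward.

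*Step 1: Fourier transform.* Let $\Gamma=\mu_m(\bar k)\subset k^\times$. Up to a universal homeomorphism, the map $(c,s)\mapsto(sc,s^m)$ is an étale $\Gamma$-cover of $\mathbb A^1\times\mathbb G_m$. By (1), it pulls $M$ back to $M_1\boxtimes\bar{\mathbb Q}_\ell$.

By (Y1), $[m]^*E$ is therefore the restriction to $\mathbb G_m$ of the unshifted Fourier transform $\widehat M_1$. Base change and Verdier duality for the Fourier transform [La1] give $\Gamma$-equivariant isomorphisms

$$R\Gamma_c(\mathbb A^1,\widehat M_1)=i^*M_1(-1)[-2],\qquad R\Gamma(\mathbb A^1,\widehat M_1)=i^!M_1 .$$

The cone of $R\Gamma_c\to R\Gamma$ is the cohomology of inertia at $s=\infty$. Its $\Gamma$-invariant part is $R\Gamma(I,E)$.

For $?\in\{*,!\}$ we also have $R\Gamma_c(\mathbb G_m,i^?M)=(i^?M_1)^\Gamma\otimes R\Gamma_c(\mathbb G_m)$. Therefore

$$(q-1)\operatorname{tr}(\mathrm{Frob},R\Gamma(I,E))=\sum_{x\in k^\times}\delta M(x).$$

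*Step 2: localization.* By properness and Lemma 4, $\delta M(x)$ is the contribution of the single point $(1,x)$. Let $j$ be the inclusion of $\{a\neq0\}$ in $Y$. The localization triangle gives

$$\delta M(x)=(1-q)f(1)-\operatorname{tr}(j_*j^*F)_{(1,x)}.$$

*Step 3: blowing up.* The weighted blow-up

$$((C\setminus1)\times\mathbb A^1)/\mathbb G_m\to C,\qquad (w,\rho)\mapsto\rho\cdot w,$$

is proper. It is an isomorphism away from $1$, and its fibre over $1$ is $S$.

By Proposition 3(iii), $a$ pulls back to $\rho\tilde a$. Add the translations in $\rho$ to $J$. Then $\rho$ is transversal everywhere, and $(\rho,\tilde a)$ is transversal along $D$ by Proposition 3(ii). Proper base change and (T3) give

$$\operatorname{tr}(j_*j^*F)_{(1,x)}=(1-q)\sum_{(S\setminus D_x)(k)}f+(1-q)^2\sum_{D_x(k)}f .$$

Combining the three steps proves the formula.

Finally, let $E_{\rm un}$ be the part of $E$ on which $I$ acts unipotently. Then $R\Gamma(I,E)$ is computed by the monodromy operator $E_{\rm un}\to E_{\rm un}(-1)$. So the trace of $\mathrm{Frob}^n$ on it is $(1-q^n)\operatorname{tr}(\mathrm{Frob}^n,E_{\rm un})$. These traces all vanish exactly when $E_{\rm un}=0$, that is, when $E^I=0$. ∎

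*Example.* For $\mathrm{SL}_2$ we have $S=\mathbb P^1$, the function $f$ is constant, and after rescaling $D=\{y_0^2=xy_1^2\}$. In characteristic $2$ every fibre $D_x$ is non-reduced, but $D\cong\mathbb G_m$ is still smooth. One finds $\tau=0$ for all $p$.

## 5. The generic case

**Proposition 6.** *There is a dense open $B^\circ\subset B$ such that (RY) holds for $\mathrm{Kl}_\lambda$ at every point $\lambda$ of $B^\circ$ over a finite field.*

*Proof.* The complex $M_1$ is defined on $\mathbb A^1\times B$ and commutes with base change. Choose $B^\circ$ so that, over it:

- $|W|$ is invertible, hence so is $m$, and $\mathfrak g\cong\mathfrak g^*$;
- the cohomology sheaves of $M_1$ are lisse outside a divisor that is finite étale over $B^\circ$.

By Abhyankar's lemma, $M_1$ is everywhere tame on each fibre. Fix such a fibre.

*The conductor.* Since $\widehat M_1$ is a local system on $\mathbb G_m$, the perverse cohomology sheaves of $M_1$ in nonzero degrees are geometrically constant. Laumon's stationary phase formula [La1, §2] gives, at $\infty$,

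$$[m]^*E\cong\bigoplus_{c\in\bar k}\mathcal L_\psi(cs)\otimes \mathcal T_c . \tag{5}$$

Here $\mathcal T_c$ is tame, and its rank is the dimension of the vanishing cycles of $M_1$ at $c$.

We claim that $\operatorname{rank}\mathcal T_0=r$. By Lemma 4, only the point $1$ contributes vanishing cycles at $c=0$.

By Lemma 1, $X_0\,dz$ is discrete, so $\operatorname{Sp}(X_0\,dz)\cap C=\{1\}$. Thus $a_1$ is transversal on $C\setminus1$ with $x=1$ fixed. Use the blow-up above and (T3), as in A'Campo's formula. The nearby cycles of $a$ at $1$ then have Euler characteristic

$$\chi_c(S\setminus D_1,F)=\chi_c(\{w\in C:a_1(w,1)=1\},F).$$

The stabilizer of $X_0$ has dimension at least $r$, and by discreteness it contains no $\mathbb G_a$. So it contains a maximal torus. This torus preserves $a_1$ and the strata, and has no fixed point in $C\setminus1$. Hence the Euler characteristic above is $0$. Since $\chi(F_1)=r$, the claim follows.

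By (5), $m\operatorname{Sw}(E)=\dim\hat{\mathfrak g}-r=|\Phi|$.

*The invariants.* By (5), the image of wild inertia in the adjoint group $\hat G$ is an abelian $p$-group. As $p\nmid|W|$, it lies in a maximal torus $\hat T$. Its fixed space in $\hat{\mathfrak g}$ has dimension $r$, so it is $\hat{\mathfrak t}$. Hence $I$ normalizes $\hat T$, and $\hat{\mathfrak g}^I=\hat{\mathfrak t}^{\,w}$, where $w\in W$ is the image of a tame generator.

On wild inertia, each root $\alpha$ of $\hat T$ restricts to some $\mathcal L_\psi(c_\alpha s)$ with $c_\alpha\ne0$. The map $\alpha\mapsto c_\alpha$ is additive. The tame generator multiplies $s$ by a primitive $m$-th root of unity. So $(c_\alpha)$ is a regular eigenvector of $w$ modulo $p$, with eigenvalue of order $m$.

Since $p\nmid|W|$, this eigenvector lifts to characteristic zero. By Springer [Sp, §4], $w$ is regular of order $m$, and all such elements are conjugate. By §2.1 they are elliptic. So $\hat{\mathfrak t}^{\,w}=0$. ∎

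## 6. Specialization to all primes

**Proposition 7.** *Under (H), $E^I=0$ for every stable $\lambda$.*

*Proof.* The schemes $C$, $S$ and $D\subset S\times\mathbb G_m\times B$ are defined over $R$. By (2), $D$ is preserved by the action

$$s\cdot(w,x)=(\operatorname{Ad}(\eta(s))w,\ s^mx).$$

So is the closed subset of $S\times\mathbb G_m\times B$ where $a_1$ is not transversal. The image of that subset in $B$ is thus the image of its slice $x=1$. This image is closed, because $S$ is projective. Let $B'$ be its open complement. By Proposition 3(ii), $B'$ contains our $\lambda$.

We claim that $\tau$ is the trace function of a virtual lisse sheaf on $B'$. This is clear for the terms involving $f(1)$ and $S$.

For the remaining term, let $\mathcal N$ be the proper pushforward of $F|_D$ to $\mathbb G_m\times B'$. By (T2), it is ULA over $B'$. Equivariance gives $[m]^*\mathcal N=\bar{\mathbb Q}_\ell\boxtimes\mathcal N_1$, where $\mathcal N_1=\mathcal N|_{x=1}$.

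Let $\Theta=\mu_m(R)$, an abstract cyclic group of order $m$. It acts transitively on every geometric fibre of $[m]$, including in characteristics dividing $m$. Hence

$$\mathcal N=([m]_*\bar{\mathbb Q}_\ell\boxtimes\mathcal N_1)^\Theta . \tag{6}$$

So $\bar{\mathbb Q}_\ell\boxtimes\mathcal N_1^\Theta$ is a direct summand of $\mathcal N$, and is therefore ULA over $B'$. This means that $\mathcal N_1^\Theta$ is lisse on $B'$. By (6) again,

$$\sum_{x\in k^\times}\ \sum_{D_x(k)}f=(q-1)\operatorname{tr}(\mathrm{Frob},\mathcal N_1^\Theta).$$

This proves the claim.

By Propositions 5 and 6, $\tau$ vanishes on $B^\circ\cap B'$. The scheme $B'$ is normal and irreducible, so by Chebotarev's theorem the Frobenius elements at these points are dense in $\pi_1(B')$. Hence $\tau$ vanishes at every point of $B'$ over a finite field. Proposition 5 now gives $E^I=0$. ∎

The next bound does not need (H).

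**Proposition 8.** *For every stable $\lambda$, $\dim H^1_c(\mathbb G_{m,\bar k},E)\le d$.*

*Proof.* We replace $\mathcal L_\psi$ by Laumon's homogeneous Fourier kernel [La2]. This is $\Psi=\iota_*\bar{\mathbb Q}_\ell$ for $\iota:\mathbb A^1\setminus\{1\}\to\mathbb A^1$. It is defined and ULA over $\mathbb Z[1/\ell]$.

Let $\mathcal G$ be a complex on $\mathbb A^1_{\bar k}$ that is equivariant for scaling. The cone of $R\Gamma(\mathbb A^1,\mathcal G)\otimes\bar{\mathbb Q}_\ell\to\mathcal G$ is equivariant and has zero stalk at $0$. So it is the extension by zero of a constant complex $\mathcal A$ on $\mathbb G_m$.

The functors $R\Gamma_c(-\otimes\mathcal L_\psi)$ and $R\Gamma_c(-\otimes\Psi)$ both kill constant complexes, and both send this cone to $\mathcal A[-1]$. Taking $\mathcal G=a_!F$, we obtain

$$H^i_c(\mathbb G_m,E)\cong H^i(\mathcal M_\lambda),\qquad \mathcal M=(Y\times B\to B)_!\,(F\otimes a^*\Psi).$$

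By (1), $\{a\neq0\}\cong\mathbb G_m\times\{a=1\}$. On this set $F\otimes a^*\Psi$ is an external product with $\Psi$, and near $a=0$ it equals $F$. Hence $(F\otimes a^*\Psi)[1]$ is relatively perverse and ULA over $B$.

Pull back to an excellent trait whose closed point $o$ lies over $\lambda$ and whose generic point lies over the generic point of $B$. There $(F\otimes a^*\Psi)[2]$ is perverse.

Since $Y$ is affine, its $!$-pushforward is left t-exact, by the Artin–Gabber theorem [ILO, Exp. XV] and duality. So the costalk of $\mathcal M$ at $o$ lies in degrees $\ge2$, while $\mathcal M$ lies in degrees $\ge1$. Thus the sheaf $H^1(\mathcal M)$ has no sections supported at $o$. Its rank at $o$ is therefore at most its generic rank on $B$.

At closed points of $B^\circ$ this rank is $d$, by Proposition 6, (Y2) and the Grothendieck–Ogg–Shafarevich formula. So the generic rank is $d$. ∎

## 7. Proofs of the theorems

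**Proof of Theorem A.** Over $\bar k$ there is an exact sequence

$$0\to H^0(\mathbb G_m,E)\to E^{u}\oplus E^{I}\to H^1_c(\mathbb G_m,E)\to H^1(\mathbb P^1,j_*E)\to0 .$$

By (Y2) and Proposition 8,

$$d+\big(\dim E^I-\dim H^0(\mathbb G_m,E)\big)+\dim H^1(\mathbb P^1,j_*E)\le d .$$

Hence $E^I=H^0(\mathbb G_m,E)$ and $H^1(\mathbb P^1,j_*E)=0$.

Both statements pass to any geometric direct summand $U$ of $E$. The same sequence for $U$ and the Grothendieck–Ogg–Shafarevich formula give

$$U^I=H^0(\mathbb G_m,U),\qquad\operatorname{Sw}(U)=\dim U^u-\dim H^2_c(\mathbb G_m,U). \tag{7}$$

Since $E$ is self-dual, all of Theorem A follows once $H^0(\mathbb G_m,E)=0$. Under (H), this is Proposition 7.

It remains to treat $G=G_2$ with $p\mid m$. Here $m\in\{2,3,6\}$. Suppose $H^0(\mathbb G_m,E)\ne0$.

By purity and Deligne's semisimplicity theorem, the geometric monodromy group is reductive. Its centralizer is then reductive of positive dimension. So the monodromy group lies in a proper Levi subgroup.

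For $m=3$ and $m=6$ we have $\dim\hat{\mathfrak g}^u=4$ and $2$ respectively. Then $u$ is distinguished and lies in no proper Levi subgroup. Hence $m=p=2$ and $\dim\hat{\mathfrak g}^u=6$, so $u$ is a short root element.

The monodromy group therefore lies between the short root $\mathrm{SL}_2$ and its Levi subgroup $\mathrm{GL}_2$. So $E$ has a summand $\mathfrak{sl}_2$, and a summand $U$ on which $\mathrm{SL}_2$ acts by $\mathrm{Sym}^3$. By (7),

$$\mathfrak{sl}_2^{\,I}=0,\qquad\operatorname{Sw}(U)=1.$$

Let $\Pi\subset\mathrm{GL}_2$ be the image of wild inertia. It is a finite $2$-group, and there are three cases.

- *$\Pi$ is central.* Then $I$ has procyclic image in $\mathrm{PGL}_2$, so $\mathfrak{sl}_2^{\,I}\ne0$.
- *$\Pi$ is abelian but not central.* The tame quotient has odd order, so $I$ preserves both eigenlines of $\Pi$. Again $\mathfrak{sl}_2^{\,I}\neq0$.
- *$\Pi$ is nonabelian.* Then $[\Pi,\Pi]\subset\mathrm{SL}_2$ contains $-1$, which acts on $U$ by $-1$. So $U$ is totally wild with Swan conductor $1$, hence irreducible under $I$. Since $\dim U=4$ and the tame quotient has odd order, Clifford theory shows that $U$ is irreducible under $\Pi$. But $\Pi\subset\mathrm{GL}_2$ is monomial, so it has an abelian subgroup of index $2$. Its irreducible representations thus have dimension at most $2$.

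Each case is contradictory. ∎

**Proof of Theorem B.** The group $A$ lies in $\Gamma_0$, normalizes $\mathbf P^+$ and fixes $\lambda$. So the automorphic function in (Y3) is right $A$-invariant. By Frobenius reciprocity, the component at $\infty$ of Yun's cuspidal representation is $\pi_\lambda$.

Let $\sigma$ be a global parameter attached to this representation by V. Lafforgue. By (Y3) and Chebotarev's theorem, $\operatorname{Ad}\sigma$ is the semisimplification of $E$. By [GL, Théorème 0.1], the parameter $\varphi$ of $\pi_\lambda$ is the semisimplified restriction of $\sigma$ at $\infty$.

The monodromy operator of $\mathrm{Kl}_\lambda$ at $\infty$ lies in $\hat{\mathfrak g}^I$, which is zero by Theorem A. So $I$ acts on $E$ through a finite group, and $\operatorname{Ad}\varphi|_I\cong E|_I$. This gives (RY).

A finite subgroup of a proper parabolic subgroup lies in a Levi factor, and so fixes a nonzero vector of $\hat{\mathfrak g}$. Hence $\varphi$ lies in no proper parabolic subgroup. ∎

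## References

[CF] S. Cotner, T. Feng, *Local Langlands functoriality for Yu's supercuspidals II: Fargues–Scholze's parametrization*, arXiv:2609.16387.

[FG] Y. Fu, M. Gu, *Euler characteristics of the generalized Kloosterman sheaves for symplectic and orthogonal groups*, arXiv:2407.19700.

[FR] J. Fintzen, B. Romano, *Stable vectors in Moy–Prasad filtrations*, Compositio Math. 153 (2017).

[GL] A. Genestier, V. Lafforgue, *Chtoucas restreints pour les groupes réductifs et paramétrisation de Langlands locale*, arXiv:1709.00978.

[HNY] J. Heinloth, B.-C. Ngô, Z. Yun, *Kloosterman sheaves for reductive groups*, Ann. of Math. 177 (2013).

[HS] D. Hansen, P. Scholze, *Relative perversity*, Comm. Amer. Math. Soc. 3 (2023).

[ILO] L. Illusie, Y. Laszlo, F. Orgogozo, *Travaux de Gabber sur l'uniformisation locale et la cohomologie étale des schémas quasi-excellents*, Astérisque 363–364 (2014).

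[La1] G. Laumon, *Transformation de Fourier, constantes d'équations fonctionnelles et conjecture de Weil*, Publ. Math. IHÉS 65 (1987).

[La2] G. Laumon, *Transformation de Fourier homogène*, Bull. Soc. Math. France 131 (2003).

[Lu] G. Lusztig, *Singularities, character formulas, and a q-analog of weight multiplicities*, Astérisque 101–102 (1983).

[R] B. Romano, *Stable vectors in dual Vinberg representations of $F_4$*, arXiv preprint, 2021.

[RLYG] M. Reeder, P. Levy, J.-K. Yu, B. Gross, *Gradings of positive rank on simple Lie algebras*, Transform. Groups 17 (2012).

[RY] M. Reeder, J.-K. Yu, *Epipelagic representations and invariant theory*, J. Amer. Math. Soc. 27 (2014).

[Sp] T. A. Springer, *Regular elements of finite reflection groups*, Invent. Math. 25 (1974).

[T] G. K.-F. Tam, *Endoscopic liftings and parameters of epipelagic representations for classical groups*, arXiv:2609.28189.

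[XY] D. Xu, L. Yi, *Frobenius structure on rigid connections and arithmetic applications*, arXiv:2603.09252.

[XZ] D. Xu, X. Zhu, *Bessel F-isocrystals for reductive groups*, Invent. Math. 227 (2022).

[Y] Z. Yun, *Epipelagic representations and rigid local systems*, Selecta Math. 22 (2016); arXiv:1401.7647.

[Z] X. Zhu, *Frenkel–Gross' irregular connection and Heinloth–Ngô–Yun's are the same*, Selecta Math. 23 (2017).
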